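# Maximum subgraph densities at every edge density: a proof of the Day–Sarkar conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** How large can the density of a fixed graph $H$ be in a large graph of edge density $\beta$? Day and Sarkar conjectured that, for every $H$ and every $\beta$, the maximum is attained by a graph with three parts: a set of dominating vertices, a clique, and an independent set. We prove this conjecture. We also show that there are no other maximizing graphons, unless $H$ has maximum degree at most one. Both statements hold for all positive linear combinations of subgraph densities. As an application, we determine the maximum density of every complete bipartite graph in closed form. The proof adapts the staircase perturbation method that Lieb and Sahi introduced for higher-order FKG inequalities.

## 1. Introduction

A *graphon* is a symmetric measurable function $W:[0,1]^2\to[0,1]$. For a finite simple graph $H$, put

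$$t(H,W)=\int_{[0,1]^{V(H)}}\prod_{uv\in E(H)}W(x_u,x_v)\,dx,\qquad M_H(\beta)=\max\{t(H,W):t(K_2,W)=\beta\}.$$

For $0\le r\le c\le1$, the *three-step graphon* $T_{r,c}$ is the indicator function of

$$\{(x,y):\min(x,y)\le r\ \text{ or }\ \max(x,y)\le c\}.$$

Its edge density is $c^2+2r(1-c)$. The three-step graphons of edge density $\beta$ form a one-parameter family $T_\beta(q)$, given by

$$r=1-\sqrt{1-\beta(1-q^2)},\qquad c=r+q\sqrt\beta,\qquad 0\le q\le1 .$$

The endpoints $q=0$ and $q=1$ are the *quasi-star* and the *quasi-clique*.

Nagy [15] asked whether one of these two endpoints always attains $M_H(\beta)$. Day and Sarkar [6], and independently Blekherman and Patel [3], showed that the answer is no. Day and Sarkar proposed the following replacement.

**Conjecture** (Day–Sarkar [6, Section 5])**.** For every graph $H$ and every $\beta\in[0,1]$,
$$M_H(\beta)=\max_{0\le q\le1}t(H,T_\beta(q)).$$

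### Previous results

The quasi-star or the quasi-clique is known to be optimal at every density for the following graphs:

- the two-edge path (Ahlswede and Katona [1]);
- graphs spanned by a disjoint union of edges and cycles (Alon [2]);
- the four-edge path (Nagy [15]);
- stars (Kenyon, Radin, Ren and Sadun [11] for small stars, and Reiher and Wagner [16] in general, with a correction by Cairncross and Mubayi [4]);
- all paths of odd order (Yang and Zeng [17], 2026).

For general $H$, Janson, Oleszkiewicz and Ruciński [10] determined $M_H(\beta)$ up to a constant factor. Gerbner, Nagy, Patkós and Vizer [8] proved that the quasi-clique is optimal when $\beta$ is close enough to $1$. Blekherman and Patel [3] proved that it suffices to consider threshold graphs, with no bound on the number of parts. In 2026, Zeng [18] proved the sparse asymptotic form of the conjecture: the ratio of its two sides tends to $1$ as $\beta\to0$.

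### New results

We prove the full conjecture and determine the form of all maximizers. Two graphons are *weakly isomorphic* if all their homomorphism densities agree.

**Theorem 1.** *Let $\mathcal H$ be a finite family of graphs, let $\gamma_H>0$ for $H\in\mathcal H$, and put $\Phi(W)=\sum_{H\in\mathcal H}\gamma_H\,t(H,W)$. For every $\beta\in[0,1]$,*
$$\max\{\Phi(W):t(K_2,W)=\beta\}=\max_{0\le q\le1}\Phi(T_\beta(q)).$$
*If some graph in $\mathcal H$ has a vertex of degree at least $2$, then every maximizer is weakly isomorphic to some $T_\beta(q)$.*

The degree condition is necessary, since otherwise $\Phi$ depends only on $\beta$.

To compute $t(H,T_{r,c})$, sum over the set $I$ of vertices placed in $(c,1]$. This set must be independent, and its neighbourhood $N(I)$ must be placed in $[0,r]$. So for every graph $H$ with $h$ vertices,

$$M_H(\beta)=\max_{\substack{0\le r\le c\le 1\\ c^2+2r(1-c)=\beta}}\ \sum_{I\text{ independent in }H}(1-c)^{|I|}\,r^{|N(I)|}\,c^{\,h-|I|-|N(I)|}. \tag{1}$$

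Because (1) is exact, it also applies to finite graphs whose density tends to zero. Let $\operatorname{ex}(n,m,H)$ be the maximum number of copies of $H$ in a graph with $n$ vertices and at most $m$ edges.

**Corollary 2.** *For every graph $H$ with $h$ vertices, uniformly for $n\le m\le\binom n2$,*
$$\operatorname{ex}(n,m,H)=\Big(1+O_H\Big(\frac nm\Big)\Big)\frac{n^h}{|\operatorname{Aut}H|}\max_{0\le q\le1}t\big(H,T_{2m/n^2}(q)\big).$$

For complete bipartite graphs we solve the remaining one-variable problem. This extends the theorems of Ahlswede–Katona and Reiher–Wagner.

**Theorem 3.** *Let $1\le a\le b$ with $b\ge2$, and put $\eta=1-\sqrt{1-\beta}$. Then*
$$M_{K_{a,b}}(\beta)=\max\{\beta^{(a+b)/2},\ \eta^a+\eta^b-\eta^{a+b}\},$$
*and every maximizer is weakly isomorphic to the quasi-clique or the quasi-star.*

### Method

Lieb and Sahi [12] proved the $n$-function FKG inequality on the unit square as follows. They approximate monotone sets by staircases, take an extremal configuration, and perturb it at a single descent. Their basic identity says that the functional is the average of its values at two opposite perturbations. Together with a monotonicity step, this eliminates all descents.

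We follow the same plan. Our functional is not multilinear in the staircase, and the area must stay fixed, so the averaging identity is not available. We replace it by strict convexity, in a suitable parameter, along area-preserving motions of a single corner.

For all corners but one, this convexity is elementary. For the corner nearest the diagonal, it comes from a variance inequality for the hard-core model, proved in Section 2. Section 3 carries out the perturbation argument. Section 4 shows that every maximizer is a monotone set, which completes the proof of Theorem 1. Section 5 gives the applications.

### Conventions

We use the following standard facts about graphons; see [13].

- Modulo weak isomorphism, graphons form a compact metric space under the cut distance, and each $t(H,\cdot)$ is continuous on it.
- We have $|t(H,U)-t(H,W)|\le e(H)\|U-W\|_1$.
- An $n$-vertex graph $G$ defines a graphon with $t(H,G)=\hom(H,G)/n^{v(H)}$.
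- Let $\mathbb G(n,W)$ be the random graph with independent uniform labels $x_1,\dots,x_n$, in which each $ij$ is independently an edge with probability $W(x_i,x_j)$. Then $t(H,\mathbb G(n,W))\to t(H,W)$ almost surely for every $H$.

Theorem 1 is trivial if $\beta\in\{0,1\}$ or if all degrees in $\mathcal H$ are at most $1$. **In Sections 3 and 4 we therefore assume that $0<\beta<1$ and that some graph in $\mathcal H$ has a vertex of degree at least $2$.**

Write $M(\beta)$ for the maximum of $\Phi$ at edge density $\beta$, and call a graphon attaining it a *maximizer*. Mixing a graphon with the constant $0$ or $1$ changes its edge density from $\beta$ to $\beta'$ at $L^1$ cost $|\beta-\beta'|$. Hence $M$ is continuous. We identify sets with their indicator functions.

## 2. A variance inequality

Let $F$ be a graph with $v$ vertices, and let $Z_F(\lambda)=\sum_I\lambda^{|I|}$, the sum being over independent sets. For $\lambda>0$, the *hard-core model* picks the independent set $I$ with probability $\lambda^{|I|}/Z_F(\lambda)$. Put $X=|I|$ and $\mu=\mathbb EX$. Differentiating in $\lambda$ gives

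$$\mu=\lambda Z_F'/Z_F,\qquad \operatorname{Var}X=\lambda\mu' .$$

The double counting in the next proof is in the spirit of Moon and Moser [14]. Zhang and Xu [19] use related identities to prove a different variance bound.

**Lemma 4.** *If $v\ge1$, then $\operatorname{Var}X\ge \mu^2/(\lambda v)$.*

*Proof.* Call a vertex $a$ *free* for $I$ if its closed neighbourhood $N[a]$ misses $I$. Let $U=U(I)$ be the number of free vertices. For any function $f$, the bijection $(I,a)\mapsto(I\cup\{a\},a)$ gives

$$\lambda\,\mathbb E\sum_{a\text{ free for }I}f(I\cup\{a\},a)=\mathbb E\sum_{a\in I}f(I,a). \tag{2}$$

Taking $f=1$, and then $f(J,a)=|J|-1$, we get
$$\lambda\,\mathbb EU=\mu,\qquad \lambda\,\mathbb E[UX]=\mathbb E[X(X-1)].$$
So $Y=X-\lambda U$ satisfies $\mathbb EY=0$ and $\mathbb E[XY]=\mu$.

For $a\in J$, let $P(J,a)$ be the number of vertices $b$ with $N[b]\cap J=\{a\}$. Then
$$\sum_{a\in J}P(J,a)\le v-U(J).$$
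If $a$ is free for $I$ and $J=I\cup\{a\}$, then $U(I)=U(J)+P(J,a)$. Hence (2), with $f(J,a)=U(J)+P(J,a)$, gives
$$\lambda\,\mathbb E[U^2]\le\mathbb E[XU]+v-\mathbb EU .$$
It follows that
$$\mathbb E[Y^2]=\mathbb E[XY]+\lambda\big(\lambda\,\mathbb E[U^2]-\mathbb E[XU]\big)\le\mu+\lambda v-\lambda\,\mathbb EU=\lambda v .$$
By Cauchy–Schwarz, $\mu^2=\operatorname{Cov}(X,Y)^2\le\lambda v\operatorname{Var}X$. ∎

Define
$$\varphi_F(\lambda)=\frac{Z_F(\lambda)}{(1+2\lambda)^{v/2}},\qquad \psi_F(\lambda)=\frac{(1+2\lambda)^2}{\lambda}\,\varphi_F'(\lambda).$$

For paths of odd order, Yang and Zeng [17] showed by Descartes' rule of signs that $\varphi_F$ decreases and then increases. We need a statement that holds for all $F$ and is preserved by positive linear combinations. It is therefore essential that the factor $(1+2\lambda)^2/\lambda$ does not depend on $F$.

**Lemma 5.** *For every graph $F$, the function $\psi_F$ is nondecreasing on $(0,\infty)$. It is strictly increasing if $F$ has no isolated vertex and has a vertex of degree at least $2$.*

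*Proof.* If $v=0$, then $\psi_F=0$. Otherwise put $\nu=v\lambda/(1+2\lambda)$. Then
$$\lambda\varphi_F'=(\mu-\nu)\varphi_F,\qquad \lambda\nu'=\frac{\nu^2}{\lambda v},\qquad \psi_F=v^2\varphi_F\,\frac{\mu-\nu}{\nu^2}.$$
Differentiating and applying Lemma 4,
$$\begin{aligned}
\lambda\psi_F'&=\frac{v^2\varphi_F}{\nu^2}\Big[(\mu-\nu)^2+\operatorname{Var}X-\frac{\nu^2+2\nu(\mu-\nu)}{\lambda v}\Big]\\
&\ge\frac{v^2\varphi_F}{\nu^2}\Big(1+\frac1{\lambda v}\Big)(\mu-\nu)^2\ \ge\ 0 .
\end{aligned}$$

The function $\mu-\nu$ is rational, so $\psi_F$ is strictly increasing unless $\mu\equiv\nu$. In that case $\varphi_F$ is constant, so $Z_F(\lambda)=(1+2\lambda)^{v/2}$. Comparing coefficients of $\lambda^2$ gives $\binom v2-e(F)=v(v-2)/2$, that is, $e(F)=v/2$. This is impossible if all degrees are at least $1$ and one is at least $2$. ∎

## 3. Perturbing staircases

We work in $(0,1]^2$. A *down-set* is a set $S$ such that $(x,y)\in S$ implies $(0,x]\times(0,y]\subseteq S$. For $0\le x\le y\le1$, let
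$$R(x,y)=\big((0,x]\times(0,y]\big)\cup\big((0,y]\times(0,x]\big).$$
A *staircase* is a finite union of such sets. After discarding redundant terms, a nonempty staircase has a unique representation
$$S=\bigcup_{i=1}^kR(x_i,y_i),\qquad 0<x_1<\dots<x_k\le y_k<\dots<y_1\le1 .$$
The points $(x_i,y_i)$ are its *corners*. We also set $x_0=0$ and $y_0=1$.

A corner is *movable* if $x_i<y_i<1$. At most two corners are not movable: the first if $y_1=1$, and the last if $x_k=y_k$. So a staircase with no movable corner has the form $R(r,1)\cup R(c,c)$, and is a three-step graphon.

**Proposition 6.** *Any movable corner of a staircase can be displaced by an arbitrarily small amount, with the other corners fixed, so that the area is unchanged and $\Phi$ strictly increases.*

*Proof.* Let $(x_i,y_i)$ be a movable corner of $S$, and let $S_0=\bigcup_{j\ne i}R(x_j,y_j)$. Note that $y_i<y_{i-1}$, also when $i=1$. The *section* of $S_0$ at $x$ is the set $\{y:(x,y)\in S_0\}$.

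**Case 1: $i<k$.** Consider the disjoint intervals $I=(x_{i-1},x_{i+1}]$ and $J=(y_{i+1},y_{i-1}]$. The section of $S_0$ at every point of $I$ is $(0,y_{i+1}]$, and its section at every point of $J$ is $(0,x_{i-1}]$. In particular, $I\times I\subseteq S_0$.

Put $a=x_i-x_{i-1}$ and $b=y_i-y_{i+1}$, so that $0<a<|I|$ and $0<b<|J|$. Let
$$I_a=(x_{i-1},x_{i-1}+a]\subset I,\qquad J_b=(y_{i+1},y_{i+1}+b]\subset J.$$
Then
$$1_S=1_{S_0}+1_{I_a\times J_b}+1_{J_b\times I_a}.$$

Substitute this into $t(H,S)$ and expand the product over the edges. In each term, some variables are restricted to $I_a$, some are restricted to $J_b$, and all remaining factors are of the form $1_{S_0}$. The term vanishes if some variable is restricted to both intervals. Otherwise, suppose that $p$ variables are restricted to $I_a$ and $p'$ to $J_b$. The factors $1_{S_0}$ do not depend on where these variables lie within $I$ or $J$. So the term equals $Ca^pb^{p'}$, where $C\ge0$ does not depend on $a$ or $b$.

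Replace $(a,b)$ by $(ae^\tau,be^{-\tau})$, with $|\tau|$ small. This moves only the $i$th corner and preserves the area. The resulting staircase $S_\tau$ satisfies
$$\Phi(S_\tau)=\sum_{j\in\mathbb Z}C_je^{j\tau},$$
a finite sum with all $C_j\ge0$.

Choose $H\in\mathcal H$ with a vertex $w$ of degree $d\ge2$. Consider the term in which every edge at $w$ restricts $w$ to $J_b$ and its other end to $I_a$, while all other edges use $1_{S_0}$. This term is positive, because we may place all vertices other than $w$ in $I_a$. Thus $C_{d-1}>0$, and $\Phi(S_\tau)$ is strictly convex in $\tau$. For all small $\tau\neq0$ we get
$$\Phi(S_\tau)+\Phi(S_{-\tau})>2\Phi(S),$$
so one of the two perturbations increases $\Phi$.

**Case 2: $i=k$.** Let $J=(x_{k-1},y_{k-1}]$. The section of $S_0$ at every point of $J$ is $(0,x_{k-1}]$. Define $a,\lambda>0$ by
$$a=x_k-x_{k-1},\qquad \lambda a=y_k-x_k,$$
and note that $(1+\lambda)a<|J|$. Then $1_S=1_{S_0}+1_D$, where $D\subseteq J\times J$ is the translate of $R(a,(1+\lambda)a)$ by $(x_{k-1},x_{k-1})$. In graph terms, $D$ is a clique of measure $a$ completely joined to an independent set of measure $\lambda a$. Its area is $\alpha=a^2(1+2\lambda)$.

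Expand $t(H,S)$ as before. In a given term, let $F$ be the graph formed by the edges that use $1_D$, together with their endpoints. All variables of $F$ are restricted to $J$, and the factors $1_{S_0}$ do not depend on their positions within $J$. So the term is a nonnegative constant, independent of $a$ and $\lambda$, times
$$t(F,D)=a^{v(F)}Z_F(\lambda)=\alpha^{v(F)/2}\varphi_F(\lambda).$$
When every edge of $H$ uses $1_D$, the constant is $1$, and $F$ is $H$ with its isolated vertices removed.

Now vary $\lambda$ slightly and set $a=\sqrt{\alpha/(1+2\lambda)}$, with $\alpha$ fixed. This moves only the last corner and preserves the area. Along this curve, $\Phi$ is a finite sum
$$f(\lambda)=\sum_FC_F\,\varphi_F(\lambda),\qquad C_F\ge0 .$$
Moreover, $C_F>0$ for some $F$ that has no isolated vertex and has a vertex of degree at least $2$. By Lemma 5, $(1+2\lambda)^2f'(\lambda)/\lambda$ is strictly increasing. Every critical point of $f$ is therefore a strict local minimum, so $f$ has no local maximum. ∎

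A general down-set may have no corner to move. We handle it by trapping it between two grid staircases.

**Proposition 7.** *If a symmetric down-set $S$ is a maximizer, then it agrees almost everywhere with a three-step graphon.*

*Proof.* Divide $(0,1]^2$ into the cells $(\frac{i-1}m,\frac im]\times(\frac{j-1}m,\frac jm]$. Let $P_m$ be the union of the cells contained in $S$, and let $Q_m$ be the union of the cells meeting $S$. Both are staircases whose corners are grid points. Each diagonal $i-j=\text{const}$ contains at most one cell of $Q_m\setminus P_m$, so $|Q_m\setminus P_m|\le2/m$.

Fix $m$. Let $\mathcal K_N$ be the family of staircases $S'$ that have at most $N$ corners, have area $\beta$, and satisfy $P_m\subseteq S'\subseteq Q_m$. Describe $S'$ by $N$ points of the triangle $\{0\le x\le y\le1\}$, allowing redundant points. In the coordinatewise order, the two inclusions say:

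- every corner of $P_m$ lies weakly below one of the $N$ points;
- each of the $N$ points has $x=0$ or lies weakly below a corner of $Q_m$.

These conditions are closed, and both the area and $\Phi$ depend continuously on the points. So $\Phi$ attains a maximum on $\mathcal K_N$ whenever this family is nonempty.

Take a staircase attaining this maximum. If a corner has neither coordinate in $\frac1m\mathbb Z$, then small displacements of it preserve both inclusions. By Proposition 6, every movable corner therefore has a coordinate in $\{\frac1m,\dots,\frac{m-1}m\}$. Distinct corners have no coordinate value in common, so there are at most $(m-1)+2$ corners in total. Consequently, if $\mathcal K=\bigcup_N\mathcal K_N$ is nonempty, then $\Phi$ attains its supremum over $\mathcal K$ at some $S^*\in\mathcal K_{m+1}$.

Now let $m'$ be a multiple of $m$, so that $P_m\subseteq P_{m'}\subseteq S\subseteq Q_{m'}\subseteq Q_m$. By continuity, there is $s\in[0,1]$ for which the staircase
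$$P_{m'}\cup\big(Q_{m'}\cap(0,s]^2\big)$$
has area $\beta$. This staircase belongs to $\mathcal K$ and is within $2/m'$ of $S$ in $L^1$. So $\mathcal K$ is nonempty, and letting $m'\to\infty$ gives $\Phi(S^*)\ge\Phi(S)=M(\beta)$.

Thus $S^*$ is a maximizer among all graphons. By Proposition 6 it has no movable corner, so it is a three-step graphon. Also $|S\triangle S^*|\le2/m$. Since $m$ is arbitrary and the three-step graphons form a compact subset of $L^1$, the result follows. ∎

## 4. Every maximizer is a down-set

The existence of one maximizing down-set follows from Blekherman and Patel [3]. To classify all maximizers we need a stronger statement, which we prove with a block version of their local move.

Let $X$ be an independent set in a graph $G$, with a fixed ordering of its vertices. To *compress* $X$, replace $N(z)\cap X$, for every $z\notin X$, by the initial segment of $X$ of the same size. This preserves the number of edges.

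Compression never decreases $\hom(H,G)$. To see this, fix the set $A\subseteq V(H)$ of vertices to be mapped into $X$, which must be independent. Fix also a homomorphism $f:H-A\to G-X$. The number of extensions of $f$ that map $A$ into $X$ is

$$\prod_{w\in A}\Big|X\cap\bigcap_{b\in N_H(w)}N_G(f(b))\Big|. \tag{3}$$

Subsets of $X$ of prescribed sizes have the largest possible intersection when they are nested. So no factor in (3) decreases.

**Proposition 8.** *Every maximizer $W$ is weakly isomorphic to a symmetric down-set.*

*Proof.* **Case 1: every graph in $\mathcal H$ is a disjoint union of cliques.** Let $\theta_j$ be the eigenvalues of the integral operator with kernel $W$. For $s\ge3$,
$$t(K_s,W)\le t(C_s,W)=\sum_j\theta_j^s\le\Big(\sum_j\theta_j^2\Big)^{s/2}=\Big(\int W^2\Big)^{s/2}\le\beta^{s/2}.$$
The quasi-clique gives equality for all $s$, and densities are multiplicative over components. Some graph in $\mathcal H$ has a component $K_s$ with $s\ge3$, so the maximizer $W$ must give equality for that $s$. Then $W$ is $\{0,1\}$-valued almost everywhere and has rank one. Hence $W=1_{A\times A}$ almost everywhere for some set $A$, and $W$ is weakly isomorphic to the quasi-clique.

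**Case 2: some $H_*\in\mathcal H$ is not a disjoint union of cliques.** Then $H_*$ has a vertex $w$ with two distinct nonadjacent neighbours $a,a'$. Let $h=v(H_*)$.

Call a quadruple $(u,u',z,z')$ of distinct vertices of a graph *alternating* if $uz$ and $u'z'$ are edges while $u'z$ and $uz'$ are not. Let $\omega$ be the probability that a fixed quadruple is alternating in $\mathbb G(n,W)$. It does not depend on $n$. We claim that $\omega=0$.

Suppose that $\omega>0$. Let $n=(\ell+3)N$, and partition $[n]$ into $N$ *blocks* of size $\ell$, $N$ *pairs*, and $N$ *singletons*. Obtain $G$ from $\mathbb G(n,W)$ by deleting all edges inside blocks and inside pairs. For fixed $\ell$, only $O(n)$ edges are deleted.

A *configuration* consists of one of the pairs $\{u<u'\}$, an ordered choice of two distinct singletons $z,z'$, and an assignment of distinct blocks to the vertices of $H_*-\{w,a,a'\}$. There are $(1+o(1))N^h$ configurations. Call a configuration *good* if, in $G$:

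1. the quadruple $(u,u',z,z')$ is alternating;
2. each of $u,z,z'$ has a neighbour in each assigned block;
3. every two assigned blocks are joined by an edge.

Write $d(x)=\int W(x,y)\,dy$. A vertex with label $x$ outside a given block has no neighbour in that block with probability $(1-d(x))^\ell$. On event 1, the labels of $u,z,z'$ almost surely satisfy $d>0$. Two blocks have no edge between them with probability at most $(1-\beta)^\ell$. By dominated convergence, the probability that a configuration is good tends to $\omega$ as $\ell\to\infty$. Fix $\ell$ so that this probability is at least $\omega/2$.

Compress all the blocks, one after another. After this, in every good configuration, the first vertices of the assigned blocks are adjacent to one another and to each of $u,z,z'$. The quadruple $(u,u',z,z')$ is still alternating.

Next compress all the pairs, one after another, and call the final graph $G'$. Consider the step at which $X=\{u,u'\}$ is compressed, and a good configuration that uses this pair. Compressing the other pairs has not affected the adjacencies just described.

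Define $f$ by sending $a$ to $z$, $a'$ to $z'$, and every other vertex of $H_*-w$ to the first vertex of its assigned block. Since $aa'$ is not an edge, $f$ is a homomorphism of $H_*-w$. Consider the count (3) with $A=\{w\}$.

- Before this step the count is $0$, because $z$ and $z'$ have no common neighbour in $X$.
- After this step it is at least $1$. Every vertex in the image of $f$ had a neighbour in $X$, and so is now adjacent to $u$.

Distinct configurations with the same pair give distinct maps $f$. So $\hom(H_*,G')-\hom(H_*,G)$ is at least the number of good configurations. No homomorphism count decreases, and $e(G')=e(G)$. Therefore
$$\mathbb E\,M\big(t(K_2,G)\big)\ \ge\ \mathbb E\,\Phi(G')\ \ge\ \mathbb E\,\Phi(G)+\frac{\gamma_{H_*}\,\omega}{2(\ell+3)^h}-o(1).$$
As $N\to\infty$, the left side tends to $M(\beta)$, and $\mathbb E\,\Phi(G)$ tends to $\Phi(W)=M(\beta)$. This is a contradiction, so $\omega=0$.

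The rest is the standard description of threshold graphs and their limits [5, 7], which we recall. Almost surely, $\mathbb G(n,W)$ has no alternating quadruple. So for any two vertices $i,j$, the sets $N(i)\setminus\{j\}$ and $N(j)\setminus\{i\}$ are nested. Number the vertices in order of nonincreasing degree. Then $N(j)\setminus\{i\}\subseteq N(i)$ whenever $i<j$. Hence the graphon of this graph becomes a symmetric down-set $S_n$ after adding some diagonal cells, of total area at most $1/n$.

The section lengths of a down-set form a nonincreasing function. By Helly's selection theorem, a subsequence of $(S_n)$ converges in $L^1$ to a symmetric down-set $S$. Then $t(H,S)=t(H,W)$ for every $H$. ∎

**Proof of Theorem 1.** A maximizer exists by compactness. By Proposition 8, any maximizer is weakly isomorphic to a symmetric down-set, which is then also a maximizer. By Proposition 7, this down-set is a three-step graphon. ∎

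## 5. Applications

We first note two immediate consequences of Theorem 1.

*Stability.* Suppose that $H$ has a vertex of degree at least $2$, that $t(K_2,G_n)\to\beta$, and that $t(H,G_n)\to M_H(\beta)$. By compactness, the cut distance from $G_n$ to the set of optimal graphons $T_\beta(q)$ tends to $0$.

*Decidability.* By (1) and the Tarski–Seidenberg theorem, $M_H$ is a semialgebraic function that can be computed from $H$. So, given $H$ and a polynomial $p$ with rational coefficients, one can decide whether $t(H,W)\le p(t(K_2,W))$ holds for all $W$. In contrast, general linear inequalities between homomorphism densities are undecidable [9].

### Proof of Corollary 2

The function $M_H$ is nondecreasing. Multiplying a graphon by $\theta\in[0,1]$ shows that $M_H(\theta\beta)\ge\theta^{e(H)}M_H(\beta)$. Every graph defines a graphon, so
$$|\operatorname{Aut}H|\operatorname{ex}(n,m,H)\le n^hM_H(2m/n^2).$$

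For the lower bound, put $C=3(h+1)$. We may assume $m>Cn$, since otherwise the error term makes the lower bound trivial. Put $n'=n-C>0$ and $\beta'=2(m-Cn)/n^2$.

Let $p_1,p_2,p_3$ be the part measures of a three-step graphon attaining $M_H(\beta')$. Choose integers $n_i\ge p_in'+h$ with sum $n$, and form the corresponding three-part graph with parts of sizes $n_i$. It has at most $\beta'n'^2/2+Cn\le m$ edges.

For $j\le h$ we have $n_i(n_i-1)\cdots(n_i-j+1)\ge(p_in')^j$. So the number of injective homomorphisms from $H$ into this graph is at least
$$n'^{\,h}M_H(\beta')\ge\Big(1-\frac Cn\Big)^h\Big(1-\frac{Cn}m\Big)^{e(H)}n^hM_H(2m/n^2).$$
Since $1/n\le n/m$, the corollary follows from Theorem 1. ∎

### Proof of Theorem 3

We may assume $0<\beta<1$. Conditioning on the largest of the $a$ variables on one side of $K_{a,b}$ gives
$$f:=t(K_{a,b},T_{r,c})=r^a+(c^a-r^a)c^b+(1-c^a)r^b .$$
The three-step graphons of edge density $\beta$ are parametrized by $c\in[\eta,\sqrt\beta]$, with
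$$r=\frac{\beta-c^2}{2(1-c)},\qquad \frac{dr}{dc}=-\frac{c-r}{1-c}.$$
The two endpoints give the two values in the theorem. By Theorem 1, it suffices to show that $f$ has no local maximum in the interior, where $0<r<c<1$.

Put $u(x)=ax^{a-1}$, $w(x)=bx^{b-1}$ and $\kappa(x,z)=u(x)w(z)+w(x)u(z)$. Let $\bar u$ and $\bar w$ be the averages of $u$ and $w$ over $[r,c]$. Define
$$A=\frac1{c-r}\int_r^c\kappa(x,c)\,dx=w(c)\bar u+u(c)\bar w,\qquad B=\frac1{1-c}\int_c^1\kappa(r,z)\,dz .$$
Then $\partial_cf=(c-r)A$ and $\partial_rf=(1-c)B$. Along the constraint curve we therefore have
$$\frac{df}{dc}=(c-r)(A-B).$$
It suffices to prove that $\frac{d}{dc}(A-B)>0$ wherever $A=B$.

At such a point, set
$$\delta_1=w(c)\big(\bar u-u(r)\big)\ge0,\qquad \delta_2=u(c)\big(\bar w-w(r)\big)>0,\qquad \delta=\delta_1+\delta_2 .$$
Then $\delta=A-\kappa(r,c)=B-\kappa(r,c)$. We have $\partial_rA=\delta/(c-r)$, $\partial_cB=\delta/(1-c)$ and $\partial_rB\ge0$. Hence
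$$\frac d{dc}(A-B)\ge\partial_cA-\frac{2\delta}{1-c}. \tag{4}$$
Let $g(z)=\kappa(r,z)-\kappa(r,c)$. We compare both terms on the right of (4) with $g'(c)=u(r)w'(c)+w(r)u'(c)$.

*The first term.* We have $\bar w=\sum_{j=0}^{b-1}c^jr^{b-1-j}$. The sequence $e_j=c^jr^{b-1-j}-r^{b-1}$ is convex with $e_0=0$, so $e_j/j$ is nondecreasing. Chebyshev's sum inequality with weights $j$, over $1\le j\le b-1$, gives
$$c\,\partial_c\bar w\ \ge\ \sum_j je_j\ \ge\ \frac{\sum_jj^2}{\sum_jj}\sum_je_j=\frac{2b-1}3\big(\bar w-w(r)\big).$$
Using also $\partial_c\bar u\ge0$ and $\bar w\ge w(r)$, we obtain
$$\partial_cA\ \ge\ w'(c)\bar u+u'(c)w(r)+u(c)\,\partial_c\bar w\ \ge\ g'(c)+\frac{b-1}c\,\delta_1+\frac{2b-1}{3c}\,\delta_2 . \tag{5}$$

*The second term.* The average of $g$ over $[c,1]$ is $\delta$, and $g(c)=0$. Let $\rho(z)=2(1-z)/(1-c)^2$, which is a probability density on $[c,1]$. Integration by parts gives
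$$\frac{2\delta}{1-c}=\int_c^1\rho\,g' .$$
The polynomial $g'$ has nonnegative coefficients and degree at most $b-2$. So $g''\le(b-2)g'/c$ on $[c,1]$, and integrating gives
$$g'(z)\le g'(c)+\frac{b-2}c\,g(z)\qquad(c\le z\le 1).$$

Since $g$ is convex and $g(c)=0$, we can write $g(c+\theta(1-c))=\theta\,\xi(\theta)$ with $\xi$ nondecreasing on $(0,1]$. The function $(\frac43-2\theta)\theta$ has integral $0$ over $[0,1]$ and changes sign once, from positive to negative. Hence
$$\int_c^1\rho\,g-\frac23\delta=\int_0^1\Big(\frac43-2\theta\Big)\theta\,\xi(\theta)\,d\theta\le0 .$$
The last three displays give
$$\frac{2\delta}{1-c}\le g'(c)+\frac{2(b-2)}{3c}\,\delta. \tag{6}$$

Combining (4), (5) and (6),
$$\frac d{dc}(A-B)\ge\frac1c\Big(\frac{b+1}3\,\delta_1+\delta_2\Big)>0 .$$
So every interior critical point of $f$ is a strict local minimum. ∎
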